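# Kapovich's fibration theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an aspherical compact Kähler manifold of complex dimension $n$. We prove that a surjection from $\pi_1X$ onto a closed hyperbolic surface group is induced by a holomorphic submersion if and only if its kernel is of type $FP_n(\mathbb Q)$. Kapovich proved the corresponding theorem for $n=2$, and it was known in higher dimensions for maps with isolated critical points. The same method proves the homotopy form of the Fernández de Bobadilla–Kollár smoothness conjecture, and Kotschick's conjecture on one-forms, in the aspherical Kähler case. Both conjectures are false in general.

## 1. Introduction

### Known results

Let $X$ be an aspherical compact complex manifold of dimension $n$, and consider an exact sequence
$$1\to K\to \pi_1X\to\pi_1S\to 1, \tag{$*$}$$
where $S$ is a closed orientable surface of genus at least $2$.

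Kapovich [Ka] proved that if $n=2$ and $K$ is finitely presented, or of type $FP_2$, then $(*)$ is induced by a holomorphic submersion $X\to S$. Hillman [Hi] and Kotschick [Ko1] independently treated the case where $K$ is a surface group.

For Kähler $X$ of arbitrary dimension, the following results are known.

* If $K$ is finitely generated, then for some complex structure on $S$ the sequence $(*)$ is induced by a holomorphic map $f:X\to S$ with connected fibres (Catanese [Ca, Theorem A], refining the Siu–Beauville theorem).
* If the critical set of $f$ is **finite** and nonempty, then $H_n(K;\mathbb Q)$ is infinite dimensional (Nicolás–Py [NP], extending Dimca–Papadima–Suciu [DPS] and Biswas–Mj–Pancholi [BMP]).
* If $X$ is projective and $K$ has a finite classifying space, then $f$ is a rational homology fibre bundle (a special case of Liu–Maxim–Wang [LMW]).

The remaining difficulty is that non-isolated critical points can be invisible to topology. Corrêa, Kollár, Schreieder and Wang [CKSW] recently constructed morphisms from smooth projective varieties to curves that have critical points and yet are homotopy fibre bundles. Their examples start in dimension $5$, and they show that there are none in dimension at most $3$. These examples disprove conjectures of Fernández de Bobadilla–Kollár [FK] and Kotschick [Ko2].

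### New results

A group $K$ is of type $FP_n(\mathbb Q)$ if $\mathbb Q$ has a free $\mathbb QK$-resolution that is finitely generated in degrees $\le n$. For $n\ge1$ such a group is finitely generated. Finitely presented groups are of type $FP_2(\mathbb Q)$.

**Theorem A.** *Let $X$ be an aspherical compact Kähler manifold of any dimension $n$, with an exact sequence $(*)$. The following are equivalent.*

1. *$K$ is of type $FP_n(\mathbb Q)$.*
2. *For some complex structure on $S$, the sequence $(*)$ is induced by a holomorphic submersion $X\to S$ with connected fibres.*
3. *$K$ is the fundamental group of an aspherical compact Kähler manifold of dimension $n-1$.*

*The same holds when $S$ has genus $1$, provided that $\pi_1X\to\pi_1S$ is induced by a holomorphic map.*

There is no hypothesis on the critical set. We do not assume that $\pi_1X$ is linear or residually finite, or that the universal cover is Stein.

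In genus $1$ the index $n$ is optimal for every $n\ge2$, since there are maps with critical points whose kernel is of type $FP_{n-1}$ [DPS, NP]. In genus $\ge2$ it is optimal for $n=2$ by [Ka]. We make no optimality claim in the remaining cases.

A proper holomorphic map $f:X\to Y$ is a *homotopy fibre bundle* if $Y$ is covered by open sets $U$ such that $f^{-1}(y)\hookrightarrow f^{-1}(U)$ is a homotopy equivalence for all $y\in U$.

**Theorem B.** *Let $f:X\to Y$ be a proper holomorphic map of complex manifolds that is a homotopy fibre bundle. Suppose that $X$ has a Kähler form whose class vanishes on $\pi_2$ of every fibre. (This holds if $X$ is Kähler and the fibres are aspherical.) Then $f$ is a submersion.*

**Theorem C.** *Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$, and let $\eta$ be a real harmonic one-form. Each of the following implies that $\eta$, and hence the holomorphic form $\eta^{1,0}$, has no zeros.*

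1. *The class $[\omega]$ vanishes on $\pi_2X$, and $\eta$ is cohomologous to a closed real one-form without zeros.*
2. *$X$ is aspherical, and the periods of $\eta$ define a surjection $\pi_1X\to\mathbb Z$ whose kernel is of type $FP_n(\mathbb Q)$.*

Part (1) proves Kotschick's conjecture for these manifolds in every dimension. For projective threefolds the conjecture is a theorem of Hao–Schreieder [HaS].

A *Hilbert local system* is a local system given by a unitary representation of the fundamental group on a Hilbert space of any dimension. Theorems A and B follow from the next result, which says that such local systems detect critical points.

**Theorem D.** *Let $(M,\omega)$ be a connected Kähler manifold of dimension $n$, with $\omega$ exact on the universal cover. Let $V\subset M$ be an open set admitting a proper holomorphic map to a ball. Let $g:V\to\mathbb C$ be holomorphic, with critical set nonempty, compact, and contained in $g^{-1}(0)$. Put $h=\operatorname{Re}g$.*

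*Then there is a Hilbert local system $\mathcal H$ on $M$ such that, for every sufficiently small $a>0$,*
$$H^j\big(\{h<a\},\{h\le -a\};\mathcal H\big)\neq0\qquad\text{for } j=n \text{ or } j=n+1 .$$

### Method and credits

On the universal cover there are line bundles $L_t$ of curvature $t\omega$ for every real $t>0$. This device is due to Gromov [Gr]. We show that the $L^2$ holomorphic $L_t$-valued $n$-forms have no common zero, however small $t$ is. Related uses of the $\bar\partial$-method and of positivity on coverings appear in Napier–Ramachandran [NR] and Di Cerbo–Di Cerbo [DD].

A form that is nonzero at a critical point forces a Witten Laplacian [Wi] to have exponentially small spectrum, uniformly in $t$. The estimates here are of Agmon type, as in Helffer–Sjöstrand [HeS]. Letting $t\to0$ gives a flat bundle of infinite rank, in the spirit of Hanke–Schick [HS]. Simpson's Kähler identities [Si] then turn the small spectrum into topological information.

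Finally, as in Kapovich's proof, one critical value in $S$ gives infinitely many in the universal cover of $S$, and this contradicts the finiteness of $K$.

## 2. Setting

We fix the following notation for Sections 2–6.

* $(M,\omega)$ is a connected Kähler manifold of dimension $n$. Its universal cover is $p:\widetilde M\to M$, and $p^*\omega=dA$ with $A$ real. By the Hurewicz theorem, such an $A$ exists when $[\omega]$ vanishes on $\pi_2M$.
* For $W\subset M$ we put $\widetilde W=p^{-1}(W)$. Objects on $M$ are pulled back without change of notation.
* $V\subset M$ is open, and $\mu:V\to\mathbb B$ is a proper holomorphic map to the unit ball of $\mathbb C^m$. We allow $m=0$, in which case $V=M$ is compact.
* $\theta$ is a closed holomorphic one-form on $V$ whose zero set $Z$ is compact and nonempty. We put $\eta=\theta+\bar\theta$.

For $t>0$, let $L_t$ be the trivial Hermitian line bundle on $\widetilde M$ with connection $d-itA$. Its curvature satisfies $i\Theta=t\omega$, so $L_t$ is a positive holomorphic line bundle. All norms $\|\cdot\|$ of forms are $L^2$ norms, and a subscript indicates the domain of integration.

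On forms with values in $L_t$, or in a Hilbert local system, define for $s\ge0$
$$\delta_s=\bar\partial+s\,\theta\wedge,\qquad D_s=\sqrt2\,(\delta_s+\delta_s^*).$$
Stars denote formal adjoints. We have $\delta_s^2=0$. The operator $D_s$ is elliptic, and $D_s^2$ preserves the total degree of forms.

For a real Lipschitz function $\psi$, the commutator $[D_s,\psi]$ has order zero and $|[D_s,\psi]u|=|d\psi|\,|u|$. Expanding both sides gives the pointwise identity
$$|D_s(\psi u)|^2=\operatorname{Re}\langle D_su,D_s(\psi^2u)\rangle+|d\psi|^2|u|^2. \tag{2.1}$$

Write $D_s=D_0+sB$, where $B=\sqrt2\,(\theta\wedge+(\theta\wedge)^*)$. Then $B^2=|\eta|^2$. The operator $B$ anticommutes with wedge product by any $(0,1)$-form and with the adjoint of that product. Hence $D_0B+BD_0$ has order zero and does not depend on the coefficient bundle.

So for each $W\Subset V$ there is a constant $C$, independent of $s$ and of the coefficients, such that
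$$\|D_su\|^2\ \ge\ s^2\big\||\eta|u\big\|^2-Cs\|u\|^2 \tag{2.2}$$
for all compactly supported smooth $u$ with support over $\overline W$. This extends to limits of such forms in the graph norm of $D_s$.

For coefficients in a Hilbert local system, put $d_s=d+s\,\eta\wedge$. The Kähler identities for the rank one harmonic bundle $(\mathcal O,s\theta)$ give $D_s^2=d_sd_s^*+d_s^*d_s$ [Si, §§1–2]. This is a local identity, so it holds for flat unitary coefficients of any rank. Therefore
$$\|D_su\|^2=\|d_su\|^2+\|d_s^*u\|^2 \tag{2.3}$$
for compactly supported $u$ in the Sobolev space $L^2_1$.

## 3. Holomorphic $n$-forms with an arbitrarily small twist

We use the Hörmander–Demailly theorem in the following form [De, Théorème 5.1].

> Let $(N,\omega)$ be a Kähler manifold of dimension $n$ that admits some complete Kähler metric. Let $L$ be a Hermitian holomorphic line bundle, and let $\varphi$ be quasi-plurisubharmonic with $i\Theta(L)+i\partial\bar\partial\varphi\ge\varepsilon\omega$, where $\varepsilon>0$. Then every $\bar\partial$-closed $L$-valued $(n,1)$-form $v$ with $\int|v|^2e^{-\varphi}<\infty$ equals $\bar\partial w$ for some $w$ with $\int|w|^2e^{-\varphi}\le\varepsilon^{-1}\int|v|^2e^{-\varphi}$.

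The preimage under $\mu$ of a ball has a complete Kähler metric, namely $\omega$ plus the pullback of the Bergman metric of that ball. Its coverings therefore have one too.

**Proposition 3.1.** *Let $W\Subset V$, $x\in\widetilde W$ and $t>0$. There is a square-integrable holomorphic $L_t$-valued $n$-form $\sigma$ on $\widetilde W$ with $\sigma(x)\ne0$.*

*Proof.* Choose preimages $V'$ and $V''$ of concentric balls under $\mu$, with $W\subset V'\Subset V''\Subset V$. For $T>0$ let $\mathcal B$ be the Hilbert space of $L^2$ holomorphic sections of $L_T$ on $\widetilde V''$.

**Step 1.** *For a suitable $T$ there is a constant $C$ such that:*

(a) *for every $y\in\widetilde V'$ there is $e_y\in\mathcal B$ with $|e_y(y)|=1$ and $\|e_y\|\le C$;*

(b) *for each $e\in\mathcal B$, the function $|e|$ is bounded on $\widetilde V'$, and $|e(y)|\to0$ as $y\in\widetilde V'$ leaves every compact subset of $\widetilde M$.*

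Since $\overline{V'}$ is compact, each $y\in\widetilde V'$ is the centre of a coordinate ball $B_y\subset\widetilde V''$, lifted from $M$, of fixed radius less than $1$. We can arrange that the metric and a Kähler potential satisfy bounds on $B_y$ independent of $y$. For fixed $T$, the bundle $L_T$ then has a holomorphic frame $\epsilon_y$ on $B_y$ whose length is $1$ at $y$ and is uniformly bounded above and below. The mean value inequality gives $|e(y)|\le C\|e\|_{B_y}$, which proves (b).

Let $z$ be the coordinate on $B_y$, and let $\chi(z)$ be a fixed cutoff equal to $1$ near $0$. The function $\varphi_y=n\chi\log|z|^2$, extended by zero, is nonpositive. It satisfies $i\partial\bar\partial\varphi_y\ge-C_1\omega$ with $C_1$ independent of $y$ and $T$. Choose $T$ so that $T\omega+\operatorname{Ric}(\omega)\ge(C_1+1)\omega$ on $V''$.

Regard sections of $L_T$ as $n$-forms with values in $(\Omega^n)^{-1}\otimes L_T$, and solve $\bar\partial w=\bar\partial(\chi\epsilon_y)$ with weight $\varphi_y$. The solution has uniformly bounded norm and is holomorphic near $y$. It vanishes at $y$ because $|z|^{-2n}$ is not integrable. Thus $e_y=\chi\epsilon_y-w$ satisfies (a).

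**Step 2.** *For $k\ge1$, let $\mathcal B_k\subset\mathcal B$ consist of the sections vanishing to order at least $k$ at $x$. Then the common zero set $\Sigma_k$ of $\mathcal B_k$ in $\widetilde V'$ is finite.*

The subspace $\mathcal B_k$ is closed and has finite codimension. Let $b_1,\dots,b_r$ be an orthonormal basis of its orthogonal complement. If $y\in\Sigma_k$, then the component of $e_y$ in $\mathcal B_k$ vanishes at $y$. Hence
$$1=|e_y(y)|^2\le C^2\sum_j|b_j(y)|^2 .$$
By (b), the set $\Sigma_k$ is relatively compact in $\widetilde M$.

The sections $(\mu_j-\mu_j(x))^ke_y$ belong to $\mathcal B_k$. So $\Sigma_k$ lies in the level set $\{\mu=\mu(x)\}$, which is closed in $\widetilde M$ and contained in $\widetilde V'$. Thus $\Sigma_k$ is a compact analytic set. On a component of dimension $d>0$ we would have $\int\omega^d>0$. This contradicts Stokes' theorem, since $\omega=dA$.

**Step 3.** Put $\kappa=t/(2T)$ and choose $k\ge n/\kappa$. The local ring at $x$ is Noetherian, so by Step 2 there are $e_1,\dots,e_l\in\mathcal B_k$ having $x$ as an isolated common zero. On the component of $\widetilde V'$ containing $x$, put
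$$\varphi=\kappa\log\sum_j|e_j|^2 .$$
This function is bounded above by (b), and it is smooth on a punctured neighbourhood of $x$. It satisfies
$$t\omega+i\partial\bar\partial\varphi\ge\tfrac t2\,\omega,\qquad e^{-\varphi}\ge \mathrm{const}\cdot|z|^{-2n}\ \text{ near }x .$$

Let $\sigma_0$ be a smooth $L_t$-valued $(n,0)$-form, supported in a sufficiently small neighbourhood of $x$, that is holomorphic and nonzero near $x$. Solve $\bar\partial w=\bar\partial\sigma_0$ with weight $\varphi$. As before $w(x)=0$. Moreover $w\in L^2$, because $\varphi$ is bounded above. Take $\sigma=\sigma_0-w$ on this component and $\sigma=0$ on the others. ∎

## 4. Small spectrum

Fix an open set $W$ with $Z\subset W\Subset V$. Let $\lambda(s,t)$ be the infimum of $\|D_su\|^2$ over smooth compactly supported $L_t$-valued forms $u$ of total degree $n$ on $\widetilde W$ with $\|u\|=1$.

**Proposition 4.1.**

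(a) *There are $c,s_0>0$ such that $\lambda(s,t)<e^{-2cs}$ for all $s\ge s_0$ and all $t>0$.*

(b) *If $W=V=M$ is compact, then $\lambda(s,t)=0$ for all $s,t>0$.*

*Proof.* Choose open sets $Z\subset W_1\Subset W_2\Subset W_3\Subset W$. Write $\delta=\delta_s$, $D=D_s$ and $\lambda=\lambda(s,t)$. We may assume $\lambda>0$. Constants $C$ below do not depend on $s\ge1$ or on $t$.

**Step 1: a closed form that is not exact.** Choose $x\in\widetilde Z$ and let $\sigma$ be as in Proposition 3.1. Then $\delta\sigma=0$. We claim that $\sigma$ is not $\delta$-exact on $\widetilde W_1$, even as a current.

By the Dolbeault lemma for currents, the complex of sheaves $(\Omega^\bullet\otimes L_t,\ s\theta\wedge)$ includes quasi-isomorphically into the complex of $L_t$-valued currents with differential $\delta$. If $\sigma$ were exact, its germ at $x$ would therefore equal $\theta\wedge\beta$ with $\beta$ holomorphic. This is impossible, since $\theta(x)=0$ and $\sigma(x)\ne0$.

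**Step 2: a cutoff that commutes with $\delta$.** On $V\setminus Z$ choose a smooth $(1,0)$-vector field $\xi$ with $\theta(\xi)=1$, and let $\iota$ be contraction with $\xi$. Then
$$\delta\iota+\iota\delta=s+N,\qquad N=\bar\partial\iota+\iota\bar\partial .$$
The operator $N$ has order zero and is independent of $t$. It has bidegree $(-1,1)$, so it is nilpotent. Thus $s+N$ is invertible. It also commutes with $\delta$, so $R=\iota(s+N)^{-1}$ satisfies $\delta R+R\delta=1$.

Choose $\chi\in C_c^\infty(W_2)$ equal to $1$ on $W_1$, and put
$$J=1-\delta(1-\chi)R-(1-\chi)R\delta=\chi+\bar\partial\chi\wedge R .$$
This is a bundle endomorphism that preserves total degree and commutes with $\delta$. It is the identity over $W_1$ and is supported over $\operatorname{supp}\chi$. Its norm is at most $C$.

**Step 3: an approximate primitive.** Let $\mathcal Z$ be the space of $L^2$ forms of degree $n$ on $\widetilde W_2$ that are $\delta$-closed as currents. Given $\alpha\in\mathcal Z$, extend $J\alpha$ by zero to $\widetilde W$. It remains closed.

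Let $\mathcal E$ be the closure, in the graph norm of $D$, of the compactly supported smooth forms of degree $n$ on $\widetilde W$. Since $\lambda>0$, the Riesz representation theorem gives $w\in\mathcal E$ with
$$\langle Dw,Dv\rangle=\langle J\alpha,v\rangle\quad\text{for all }v\in\mathcal E.$$
It satisfies $\|w\|\le C\lambda^{-1}\|\alpha\|$ and $\|Dw\|\le C\lambda^{-1/2}\|\alpha\|$. The forms $\delta w$ and $\delta^*w$ have different degrees, so each is bounded pointwise by $|Dw|$.

Put $y=\delta w$. Then
$$J\alpha=\delta(2\delta^*w)+2\delta^*y,\qquad D^2y=\delta J\alpha=0. \tag{4.1}$$
In particular $y$ is smooth and $\delta^*y$ is $\delta$-closed.

Take a real function $\zeta\in C_c^\infty(W)$ equal to $1$ near $\overline{W_3}$. Take also compactly supported Lipschitz functions $0\le\rho_k\le1$ on $\widetilde M$, equal to $1$ on an exhausting sequence of compact sets, with $d\rho_k\to0$ uniformly on $\widetilde W$. These can be built from the distance function of a complete metric lifted from $M$.

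Since $D^2y=0$, integrating (2.1) gives $\|D(\rho_k\zeta y)\|=\||d(\rho_k\zeta)|\,y\|$. Letting $k\to\infty$, we obtain
$$\|Dy\|_{\widetilde W_2}\le\big\||d\zeta|\,y\big\|. \tag{4.2}$$

*This already proves (b).* In that case take all $W_i=M$, $J=1$ and $\zeta=1$. Then (4.2) gives $Dy=0$. So (4.1) shows that $\sigma$ is exact, contrary to Step 1.

**Step 4: the error is exponentially small.** The function $|\eta|$ is bounded below on $\overline W\setminus W_2$. So for a sufficiently small $b>0$ there is a smooth function $\phi:M\to[0,b]$ with
$$\phi=0\text{ on }W_2,\qquad \phi=b\text{ outside }W_3,\qquad |d\phi|\le|\eta|/2\text{ on }W.$$

Put $\psi=e^{s\phi}-1$. We have $\psi^2w\in\mathcal E$ and $\psi J\alpha=0$. Hence (2.1) gives
$$\|D(\psi w)\|=\big\||d\psi|\,w\big\|\le\tfrac s2\big\||\eta|\psi w\big\|+Cs\|w\| .$$
The form $\psi w$ vanishes over $W_2$. So for $s$ large, independently of $t$, inequality (2.2) gives
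$$\|D(\psi w)\|\ge\tfrac34s\big\||\eta|\psi w\big\|.$$
Together these yield $\|D(\psi w)\|\le Cs\|w\|$.

Near the support of $d\zeta$, the function $\psi$ is the constant $e^{bs}-1$. It now follows from (4.2) that $\alpha'=2\delta^*y|_{\widetilde W_2}$ belongs to $\mathcal Z$ and satisfies
$$\|\alpha'\|\le C_2\,s\,e^{-bs}\lambda^{-1}\|\alpha\|,$$
with $C_2$ independent of $s$ and $t$.

**Step 5: iteration.** Suppose that $\lambda\ge2C_2se^{-bs}$. We have shown that for every $\alpha\in\mathcal Z$ there are an $L^2$ form $\beta$ and a form $\alpha'\in\mathcal Z$ with
$$\alpha=\delta\beta+\alpha'\ \text{ on }\widetilde W_1,\qquad\|\beta\|\le C\lambda^{-1/2}\|\alpha\|,\qquad\|\alpha'\|\le\tfrac12\|\alpha\|.$$
Start with $\alpha=\sigma$ and iterate. The resulting series of forms $\beta$ converges in $L^2$ to a primitive of $\sigma$ on $\widetilde W_1$. This contradicts Step 1.

Hence $\lambda<2C_2se^{-bs}$ for all large $s$, and (a) holds with $c=b/3$. ∎

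## 5. Passing to flat coefficients

**Lemma 5.1.** *Fix $s>0$ and $\varepsilon\ge0$, and suppose that $\lambda(s,t)\le\varepsilon^2$ for all $t>0$. Then there are a Hilbert local system $\mathcal H$ on $M$ and an $\mathcal H$-valued form $u\in L^2_1$ of degree $n$, supported in $\overline W$, with $\|u\|=1$ and $\|D_su\|\le\varepsilon$.*

*Proof.* Choose $t_k\to0$ and compactly supported smooth $L_{t_k}$-valued forms $u_k$ of degree $n$ on $\widetilde W$ with $\|u_k\|=1$ and $\limsup\|D_su_k\|\le\varepsilon$.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. The ultrapower $\ell^{\mathcal U}$ of a Hilbert space $\ell$ is the space of bounded sequences in $\ell$, with seminorm $\lim_{\mathcal U}\|x_k\|$, modulo null sequences. It is again a Hilbert space.

**The local system.** Take a locally finite cover of $M$ by small geodesically convex balls $B_\alpha$. Write $\omega=da_\alpha$ near $\overline{B_\alpha}$, and $a_\alpha-a_\beta=d\phi_{\alpha\beta}$ on $B_\alpha\cap B_\beta$, with all these forms and functions real. On each sheet $B'$ of $p$ over $B_\alpha$, write $A=a_\alpha+d\psi_{B'}$.

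Let $\ell_\alpha$ be the $\ell^2$ space of the set of sheets over $B_\alpha$. An $L_t$-valued $L^2$ form $v$ determines an $\ell_\alpha$-valued form on $B_\alpha$,
$$v^\alpha=\big(e^{-it\psi_{B'}}v|_{B'}\big)_{B'} .$$
In this description the connection is $d-ita_\alpha$. On overlaps we have
$$v^\alpha=e^{it\phi_{\alpha\beta}}\,U^t_{\alpha\beta}\,v^\beta,$$
where $U^t_{\alpha\beta}:\ell_\beta\to\ell_\alpha$ is a constant unitary operator. On triple overlaps,
$$U^t_{\alpha\beta}U^t_{\beta\gamma}=e^{-it(\phi_{\alpha\beta}+\phi_{\beta\gamma}-\phi_{\alpha\gamma})}\,U^t_{\alpha\gamma}.$$
The scalar factor tends to $1$ as $t\to0$. Hence the sequences $(U^{t_k}_{\alpha\beta})_k$ induce constant unitary operators $U_{\alpha\beta}:\ell_\beta^{\mathcal U}\to\ell_\alpha^{\mathcal U}$ that satisfy the cocycle condition. They define $\mathcal H$.

**Limits of forms.** Let $(e_j)$ be an orthonormal basis of $L^2(B_\alpha)$. For a bounded sequence $w_k\in L^2(B_\alpha;\ell_\alpha)$, put
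$$\operatorname{Lim}w_k=\sum_je_j\cdot\Big[\Big(\int\bar e_jw_k\Big)_k\Big]\ \in L^2(B_\alpha;\ell_\alpha^{\mathcal U}).$$
Bessel's inequality gives
$$\|\operatorname{Lim}w_k\|\le\lim\nolimits_{\mathcal U}\|w_k\|. \tag{5.1}$$

For every $\varphi\in L^2(B_\alpha)$ we have $\int\varphi\operatorname{Lim}w_k=[(\int\varphi w_k)_k]$. It follows that $\operatorname{Lim}$ commutes with restriction to open subsets and with sequences of constant unitaries. It also commutes with a differential operator, in the sense of distributions, whenever both sequences involved are bounded in $L^2$.

Equality holds in (5.1) if the $w_k$ are supported in a fixed compact subset of $B_\alpha$ and are bounded in $L^2_1$. Indeed, by Rellich's theorem, scalar functions $w$ with such support satisfy
$$\sum_{j>r}|\langle w,e_j\rangle|^2\le\varepsilon_r\|w\|_{L^2_1}^2,\qquad\varepsilon_r\to0.$$
Summing over coordinates gives the same bound for $\ell_\alpha$-valued functions. So the tails of the expansions of the $w_k$ are uniformly small.

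All of this applies to forms, using an orthonormal frame.

**The form.** Put $u^\alpha=\operatorname{Lim}u_k^\alpha$. Since $e^{it_k\phi_{\alpha\beta}}\to1$ locally uniformly, we have $u^\alpha=U_{\alpha\beta}u^\beta$. Thus the $u^\alpha$ define an $\mathcal H$-valued form $u$ supported in $\overline W$.

On $B_\alpha$, the operator $D_s$ for $L_{t_k}$ differs from the untwisted operator by a bundle map of norm $O(t_k)$. Hence $(D_su)^\alpha=\operatorname{Lim}(D_su_k)^\alpha$.

Choose real functions $\rho_\alpha\in C_c^\infty(B_\alpha)$ with $\sum\rho_\alpha^2=1$. Only finitely many of their supports meet $\overline W$. Applying (5.1) to $\rho_\alpha(D_su_k)^\alpha$ and summing the squares gives $\|D_su\|\le\varepsilon$.

Gårding's inequality, applied to each coordinate and summed, shows that the forms $\rho_\alpha u_k^\alpha$ are bounded in $L^2_1$. Hence $u\in L^2_1$, and
$$\|u\|^2=\sum_\alpha\lim\nolimits_{\mathcal U}\|\rho_\alpha u^\alpha_k\|^2=1. \qquad ∎$$

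We will use the following form of de Rham's theorem. Let $\mathcal A^j$ be the sheaf of $\mathcal H$-valued $j$-forms $\alpha$ such that $\alpha$ and $d\alpha$ are locally $L^2$. Then $\mathcal A^\bullet$ is a fine resolution of $\mathcal H$. Indeed, the scalar Poincaré lemma on a ball is given by an $L^2$-bounded homotopy operator [IL, §4], and this operator can be applied to each coordinate.

## 6. Proof of Theorem D

Take $\theta=\frac12dg$, so that $\eta=dh$. Apply Proposition 4.1(a) and Lemma 5.1 to each large integer $s$, and let $\mathcal H$ be the Hilbert direct sum of the resulting local systems. We obtain $\mathcal H$-valued forms $u_s\in L^2_1$ of degree $n$, supported in $\overline W$, with
$$\|u_s\|=1,\qquad\|D_su_s\|\le e^{-cs}.$$
By (2.3), the norms $\|d_su_s\|$ and $\|d_s^*u_s\|$ are also at most $e^{-cs}$.

Fix $a$ with $0<a\le c/2$.

**Step 1: decay away from $h=0$.** Put $\phi=\frac12\min(|h|,a)$ and $w_s=e^{s\phi}u_s$. We claim that
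$$\|w_s\|=e^{o(s)}\qquad(s\to\infty). \tag{6.1}$$

Since $|d\phi|\le|\eta|/2$ and $a/2\le c$, we have
$$\|D_sw_s\|\le1+\tfrac s2\big\||\eta|w_s\big\|.$$
By (2.2),
$$s\big\||\eta|w_s\big\|\le\|D_sw_s\|+C\sqrt s\,\|w_s\|.$$
As $\|w_s\|\ge1$, these give $\||\eta|w_s\|\le Cs^{-1/2}\|w_s\|$.

Let $\varepsilon>0$. The function $|\eta|$ is bounded below on $\overline W\cap\{|h|\ge\varepsilon\}$. So for large $s$,
$$\|w_s\|\le2\|w_s\|_{\{|h|<\varepsilon\}}\le2e^{\varepsilon s/2}.$$
This proves (6.1).

**Step 2: two cut-off forms.** Choose a smooth function $\chi:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,-3a/4]$ and $1$ on $[-a/2,\infty)$. Put
$$v_s=\chi(h)\,e^{sh}u_s,\qquad v_s'=\chi(-h)\,e^{-sh}u_s,\qquad G=\{|h|<a\}.$$
By (6.1),
$$\langle v_s,v_s'\rangle\ \ge\ \|u_s\|^2_{\{|h|\le a/2\}}\ \ge\ 1-e^{-as/2}\|w_s\|^2\ \longrightarrow\ 1. \tag{6.2}$$
On $G$ we have $e^{s|h|}|u_s|\le e^{as/2}|w_s|$. Hence
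$$\|v_s\|_G,\ \|v_s'\|_G\ \le\ e^{as/2+o(s)}. \tag{6.3}$$

Next,
$$dv_s=\chi(h)e^{sh}d_su_s+\chi'(h)e^{sh}dh\wedge u_s .$$
The first term has norm at most $e^{(a-c)s}\le e^{-as}$ on $G$. The second is supported where $-3a/4\le h\le-a/2$. There we have $e^{sh}|u_s|=e^{3sh/2}|w_s|\le e^{-3as/4}|w_s|$.

The same computation applies to $v'_s$, because $d^*(e^{-sh}u)=e^{-sh}d_s^*u$. Therefore
$$\|dv_s\|_G,\ \|d^*v_s'\|_G\ \le\ e^{-3as/4+o(s)}. \tag{6.4}$$

**Step 3: the relative de Rham complex.** Put $O=\{h<a\}$. Let $\mathcal A_0^\bullet\subset\mathcal A^\bullet|_O$ be the subcomplex of forms that vanish on $\{h<-a\}$. Its sheaves are fine.

Near a point of $\{h=-a\}$ we have $dh\neq 0$, so we can choose a coordinate box with $h$ as first coordinate. On this box,
$$\alpha\mapsto\int_{-a}^h\iota_{\partial/\partial h}\alpha$$
is a contracting homotopy of $\mathcal A_0^\bullet$. So $\mathcal A_0^\bullet$ resolves the extension by zero of $\mathcal H|_G$ to $O$. Consequently $\mathcal A_0^\bullet(O)$ computes $H^*(O,\{h\le-a\};\mathcal H)$.

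This is a complex of Fréchet spaces. Its seminorms are the $L^2$ norms of $\alpha$ and $d\alpha$ on compact sets.

**Step 4: conclusion.** Suppose that the cohomology of this complex vanishes in degrees $n$ and $n+1$. Then $d$ maps onto the Fréchet spaces of closed forms in these degrees, so it is an open map onto them.

All the forms $v_s'$ are supported in the compact set $E_0=\overline W\cap\{h\le3a/4\}\subset O$. Openness in degree $n$ gives a compact set $E_1$, with $E_0\subset E_1\subset O$, and a constant $C$ with the following property. If $z\in\mathcal A_0^n(O)$ is closed and $\|z\|_{E_1}\le r$ with $r>0$, then $z$ has a primitive in $\mathcal A_0^{n-1}(O)$ of norm at most $Cr$ on $E_0$.

The form $v_s|_O$ belongs to $\mathcal A_0^n(O)$ and vanishes outside $G$. Openness in degree $n+1$ and (6.4) give $\beta_s\in\mathcal A_0^n(O)$ with
$$d\beta_s=dv_s,\qquad\|\beta_s\|_{E_1}\le e^{-3as/4+o(s)}.$$
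Apply the preceding paragraph to $v_s-\beta_s$, using (6.3). We obtain $\gamma_s\in\mathcal A_0^{n-1}(O)$ with
$$v_s=\beta_s+d\gamma_s\ \text{ on }O,\qquad\|\gamma_s\|_{E_0}\le e^{as/2+o(s)}.$$

Since $v_s'\in L^2_1$ has compact support in $O$, we may integrate by parts:
$$\langle v_s,v_s'\rangle=\langle\beta_s,v_s'\rangle+\langle\gamma_s,d^*v_s'\rangle .$$
Both integrands on the right vanish almost everywhere outside $E_0\cap G$. By (6.3) and (6.4), both terms have absolute value at most $e^{-as/4+o(s)}$. This contradicts (6.2). ∎

## 7. Proof of Theorem A

The implication (2)⇒(3) follows from Ehresmann's theorem and the homotopy exact sequence. The implication (3)⇒(1) is clear.

Assume (1). Then $K$ is finitely generated. By Catanese's theorem quoted in Section 1, or by hypothesis in genus $1$, the sequence $(*)$ is induced by a holomorphic map $f:X\to S$. It suffices to show that $f$ has no critical values. Its fibres are then connected, since $f_*$ is onto.

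Suppose that $f$ has a critical value. Let $q:\widetilde X\to\widetilde S$ be a lift of $f$ to the universal covers. The group $K$ acts freely on $\widetilde X$, preserving $q$, with quotient $X\times_S\widetilde S$. The set $\Sigma$ of critical values of $q$ is closed and discrete, and it is a nonempty union of infinite $\pi_1S$-orbits. Over the complement of $\Sigma$, the map $q$ is a locally trivial bundle.

For $c\in\Sigma$, choose a closed disc $\Delta$ that contains $c$ in its interior and contains no other point of $\Sigma$. Choose $y\in\Delta\setminus\{c\}$, and define the $\mathbb QK$-module
$$E_j(c)=H_j\big(q^{-1}(\Delta),q^{-1}(y);\mathbb Q\big).$$
By local triviality, its isomorphism type does not depend on $\Delta$ or $y$. As a vector space it depends only on the $\pi_1S$-orbit of $c$.

**Step 1.** *For a regular value $y$ of $q$, there is an isomorphism of $\mathbb QK$-modules*
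$$H_j(\widetilde X,q^{-1}(y);\mathbb Q)\cong\bigoplus_{c\in\Sigma}E_j(c). \tag{7.1}$$

Identify $(\widetilde S,\Sigma)$ topologically with $(\mathbb R^2,\mathbb Z\times\{0\})$. Let $\Delta_c$ be the closed square of side $1/2$ centred at $c$, and let $P=\mathbb R\times(-\infty,-1/4]$. We may take $y\in P$.

By local triviality, the inclusions
$$q^{-1}(y)\subset q^{-1}(P)\qquad\text{and}\qquad q^{-1}\Big(P\cup\bigcup_c\Delta_c\Big)\subset\widetilde X$$
are homotopy equivalences. Each $P\cap\Delta_c$ is an interval of regular values. So excision gives (7.1).

**Step 2.** *We have $E_j(c)=0$ for all $j\le n$ and all $c\in\Sigma$.*

Since $\widetilde X$ is contractible, $C_*(\widetilde X;\mathbb Q)$ is a free $\mathbb QK$-resolution of $\mathbb Q$. By (1), it is chain homotopy equivalent to a free resolution that is finitely generated in degrees $\le n$. Also, $q^{-1}(y)/K$ is a compact manifold. Taking a mapping cone, we see that $C_*(\widetilde X,q^{-1}(y);\mathbb Q)$ is equivalent to a nonnegative complex $C_*$ of free $\mathbb QK$-modules that is finitely generated in degrees $\le n$.

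Suppose that $j\le n$ is the least degree with $H_j(C_*)\ne0$. The complex splits below degree $j$, so the $j$-cycles form a direct summand of $C_j$. Hence $H_j(C_*)$ is finitely generated.

On the other hand, if one summand in (7.1) is nonzero, then so are the summands along an entire infinite orbit. An infinite direct sum of nonzero modules is not finitely generated. This contradiction proves Step 2.

**Step 3: duality.** Let $\Delta=\{|z|\le1\}\subset S$ be a coordinate disc whose centre is its only critical value. Put $N=f^{-1}(\Delta)$, and let $F\subset N$ be a smooth fibre.

Let $\mathcal H$ be any local system of $\mathbb Q$-vector spaces on $X$. Lift $\Delta$ to $\widetilde S$. The homology and cohomology of $(N,F)$ with coefficients in $\mathcal H$ are then computed from the free $\mathbb QK$-complex $C_*(q^{-1}(\Delta),q^{-1}(y);\mathbb Q)$. By Step 2 this complex is split exact through degree $n$. Thus
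$$H_j(N,F;\mathcal H)=0=H^j(N,F;\mathcal H)\qquad(j\le n).$$

Split $\partial N$ into the preimages $\partial_+$ and $\partial_-$ of two half circles. Each is the product of a smooth fibre with an interval. Poincaré–Lefschetz duality gives
$$H^j(N,\partial_-;\mathcal H)\cong H_{2n-j}(N,\partial_+;\mathcal H)=0\qquad(j\ge n).$$
Hence $H^j(N,F;\mathcal H)=0$ for all $j$.

**Step 4.** Apply Theorem D with $M=X$, $V=f^{-1}(\{|z|<1\})$ and $g=z\circ f$. Its hypotheses hold, because $\widetilde X$ is contractible and $g$ maps $V$ properly to the unit disc.

For $0<a<1$, the inclusion $\{h<a\}\subset N$ is a homotopy equivalence, and $\{h\le-a\}$ deformation retracts onto a smooth fibre. So Theorem D gives a local system $\mathcal H$ on $X$ with $H^*(N,F;\mathcal H)\ne0$. This contradicts Step 3. ∎

**Remark.** Kapovich's statement also includes non-Kähler surfaces. For these it follows from the classification of surfaces, assuming only that $K$ is finitely generated. An aspherical non-Kähler surface with $b_1\ge4$ is elliptic over a curve $C$, and its only singular fibres are multiples of smooth ones. The fundamental group of a general fibre has abelian normal image in $\pi_1S$, so this image is trivial. The induced surjection $\pi_1^{\rm orb}C\to\pi_1S$ has a finitely generated kernel of infinite index in a cocompact Fuchsian group. That kernel is therefore trivial. So there are no multiple fibres, and $X\to C$ is the required submersion.

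## 8. Proofs of Theorems B and C

### Proof of Theorem B

Suppose that $f$ is not a submersion. Choose $U$ as in the definition of a homotopy fibre bundle, and a component $M$ of $f^{-1}(U)$ containing a critical point. Replace $f$ by its restriction $M\to U$. Each fibre includes into $M$ as a homotopy equivalence, so the Kähler class vanishes on $\pi_2M$.

We first find a function with compact critical set. Let $\Lambda\subset T^*U$ be the image of
$$\Gamma=\{(x,\xi)\in f^*T^*U:\ \xi\circ df_x=0\}.$$
By Remmert's proper mapping theorem, $\Lambda$ is analytic. It is not contained in the zero section. The Liouville form pulls back to zero on the smooth locus of $\Gamma$, by the equation defining $\Gamma$. By generic smoothness it therefore vanishes on the smooth locus of $\Lambda$, so this locus is isotropic.

Choose a smooth point $(y,\xi)$ of $\Lambda$ with $\xi\ne0$. A general Lagrangian subspace of $T_{(y,\xi)}T^*U$ meets both $T_{(y,\xi)}\Lambda$ and the vertical subspace only in $0$. In local coordinates it is the graph of a symmetric matrix. Hence there is a polynomial $k$ of degree at most $2$, with $k(y)=0$ and $dk_y=\xi$, such that $(y,\xi)$ is an isolated point of $\Lambda\cap\operatorname{graph}(dk)$.

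Choose coordinates centred at $y$ with $k$ as the first coordinate, and let $\mathbb B\subset U$ be a small ball in these coordinates. Put $V=f^{-1}(\mathbb B)$ and $g=k\circ f$. The critical set of $g$ is a nonempty closed subset of $f^{-1}(y)$. So Theorem D applies.

Now let $\mathcal H$ be any local system on $M$. By proper base change and the hypothesis, the map from the constant sheaf with value $H^j(M;\mathcal H)$ to $R^jf_*\mathcal H$ is an isomorphism on every stalk. By the Leray spectral sequence, the restriction
$$H^*(M;\mathcal H)\to H^*(f^{-1}(P);\mathcal H)$$
is then an isomorphism for every nonempty, locally closed, convex set $P\subset\mathbb B$.

Take $P=\{\operatorname{Re}k<a\}$ and $P=\{\operatorname{Re}k\le-a\}$ for small $a>0$. It follows that the relative cohomology in Theorem D vanishes, a contradiction. ∎

### Proof of Theorem C

Write $\eta=\theta+\bar\theta$ with $\theta$ closed and holomorphic, and suppose that $\theta$ has a zero. Let $\mathbb C_{s\eta}$ be the rank one local system of flat sections of $d+s\eta$. Up to isomorphism it depends only on the cohomology class of $s\eta$.

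For each $s>0$, apply Proposition 4.1(b) and Lemma 5.1 with $\varepsilon=0$. By (2.3), we get a Hilbert local system $\mathcal H_s$ and a form $u\ne0$ of degree $n$ with $d_su=0=d_s^*u$. Such a form is orthogonal to every $d_s$-exact form in $\mathcal A^n(X)$. Locally $d_s$ is conjugate to $d$, so $(\mathcal A^\bullet,d_s)$ is a fine resolution of $\mathcal H_s\otimes\mathbb C_{s\eta}$. Hence
$$H^n(X;\mathcal H_s\otimes\mathbb C_{s\eta})\ne0\qquad\text{for every }s>0. \tag{8.1}$$
We show that each hypothesis contradicts (8.1).

**Case (1).** Let $\eta'$ be a closed form without zeros that is cohomologous to $\eta$, and put $d'=d+s\eta'\wedge$. Choose a real vector field $v$ with $\eta'(v)=1$.

Its flow $\Phi_r$ preserves $\eta'$. Using parallel transport, the flow acts on $L^2$ forms with values in any Hilbert local system. This action commutes with $d'$ and has norm at most $e^{C|r|}$, with $C$ independent of the local system.

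Cartan's formula reads $d'\iota_v+\iota_vd'=\mathcal L_v+s$. So for $s>C$ the bounded operator
$$P=\int_0^\infty e^{-sr}\,\iota_v\Phi_{-r}^*\,dr$$
satisfies $d'P+Pd'=1$. This contradicts (8.1).

**Case (2).** Let $K$ be the kernel, and let $\gamma\in\pi_1X$ map to a generator of $\mathbb Z$. Replacing $\gamma$ by $\gamma^{-1}$ if necessary, we may assume that $\gamma$ acts on $\mathbb C_{s\eta}$ by $e^{-s}$.

Choose a free $\mathbb QK$-resolution $P_*$ of $\mathbb Q$, with $P_j$ of finite rank $r_j$ for $j\le n$. Choose an augmentation-preserving chain map $\tau:P_*\to P_*$ with $\tau(kx)=\gamma^{-1}k\gamma\,\tau(x)$ for $k\in K$.

Put $\mathcal V=\mathcal H_s\otimes\mathbb C_{s\eta}$. The action of $\gamma$ on $H^*(K;\mathcal V)$ is induced by the cochain map $\Psi(\varphi)=\gamma\circ\varphi\circ\tau$. For $j\le n$, the cochains of degree $j$ form the Hilbert space $\mathcal H_s^{\,r_j}$. On this space $\|\Psi\|\le Ce^{-s}$, where $C$ depends only on the matrices of $\tau$.

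The $n$-cocycles form a closed $\Psi$-invariant subspace. So for large $s$, the Neumann series inverts $1-\Psi$ on the cochains of degree $<n$ and on the $n$-cocycles. Thus $1-\gamma$ is bijective on $H^j(K;\mathcal V)$ for $j\le n$.

The Wang exact sequence now gives $H^n(\pi_1X;\mathcal V)=0$. Since $X$ is aspherical, this contradicts (8.1). ∎
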